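\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand\eps{\varepsilon}
\newcommand\Ex{\mathbb{E}}
\renewcommand\Pr{\mathbb{P}}
\newcommand\cC{\mathcal{C}}
\newcommand\cP{\mathcal{P}}
\newcommand\cW{\mathcal{W}}
\newcommand\by{\mathbf{y}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{The Ramsey number of two four-cycles versus a clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2005, Alon and R\"odl determined the order of magnitude of the Ramsey number $R(C_4,\ldots,C_4,K_k)$ whenever there are at least three four-cycles. For two four-cycles their bounds differ by a power of $\log k$.

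In this note we close the gap, showing that $R(C_4,C_4,K_k) = \Theta(k^2/(\log k)^2)$, and we do the same for cycles of length $6$ and $10$. We also improve the lower bound on $R(C_4,K_k)$ by a factor of order $\sqrt{\log k}$. Both results follow from a new bound on the number of independent sets in $C_4$-free expanders.
\end{abstract}

\maketitle

\section{Introduction}

Among the oldest questions in Ramsey theory is that of how small the independence number of a graph can be if it avoids a given subgraph. For the triangle the answer is known up to a constant factor, while for the four-cycle even the exponent is unknown; see the survey~\cite{CFS}. We will be concerned with the multicolour version of the latter problem.

\begin{defn}
Given graphs $H_1,\ldots,H_r$, the Ramsey number $R(H_1,\ldots,H_r)$ is the smallest $N$ with the following property: however the edges of $K_N$ are coloured with $1,\ldots,r$, for some $i$ there is a copy of $H_i$ in colour $i$.
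\end{defn}

For a single four-cycle, the best bounds of which we are aware are
\begin{equation}\label{eq:C4}
\frac{c k^{3/2}}{\log k} \le R(C_4,K_k) \le \frac{C k^2}{(\log k)^2}.
\end{equation}
The upper bound is due to Szemer\'edi and to Caro, Li, Rousseau and Zhang~\cite{CLRZ}. The lower bound was proved in 2010 by Bohman and Keevash~\cite{BK}, improving on Spencer~\cite{Sp}, and was later recovered from a different construction by Mubayi and Verstra\"ete~\cite{MV}.

Alon and R\"odl~\cite{AR} discovered that the problem becomes more tractable when further colours are added. They considered the cycles $C_{2\ell}$ with $\ell \in \{2,3,5\}$, which are the even cycles whose Tur\'an number is known up to a constant factor, and proved that
\begin{equation}\label{eq:AR}
R(C_{2\ell},\ldots,C_{2\ell},K_k) = \Theta\bigg( \Big( \frac{k}{\log k} \Big)^{\ell/(\ell-1)} \bigg)
\end{equation}
for any fixed number of cycles greater than two. For two cycles they obtained~\eqref{eq:AR} only up to a polylogarithmic factor. For example, their lower bound on $R(C_4,C_4,K_k)$ is $k^2/(\log k)^{4+o(1)}$, and a similar gap appears in the work of Lenz and Mubayi~\cite{LM}.

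Several related logarithmic gaps have been closed or narrowed in the past year. Andrades, Campos and Morris~\cite{ACM} determined the order of $R(K_3,K_3,K_k)$, which had also been left open in~\cite{AR}. Following Mattheus and Verstraete~\cite{MaV} and Brada\v{c}~\cite{B}, the numbers $R(K_s,K_k)$ were determined up to a factor of $(\log k)^{o(1)}$ by OpenAI~\cite{O1,O2} for $s \ge 5$, and by Chen~\cite{Ch} and Lin and Zhang~\cite{LZ} for $s = 4$. Our main result settles the case of two even cycles.

\begin{theorem}\label{thm:two}
For each $\ell \in \{2,3,5\}$, we have
$$R(C_{2\ell},C_{2\ell},K_k) = \Theta\bigg( \Big( \frac{k}{\log k} \Big)^{\ell/(\ell-1)} \bigg)$$
as $k \to \infty$. In particular, $R(C_4,C_4,K_k) = \Theta\big( k^2/(\log k)^2 \big)$.
\end{theorem}

Thus~\eqref{eq:AR} holds for every fixed number of cycles other than one. It is not expected to hold for one: Erd\H{o}s conjectured that $R(C_4,K_k) \le k^{2-c}$ for some $c > 0$ (see~\cite{CFS}). We do not resolve that conjecture, but in Section~\ref{sec:one} we use half of our colouring to improve the lower bound in~\eqref{eq:C4}.

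\begin{theorem}\label{thm:one}
For each $\ell \in \{2,3,5\}$, we have
$$R(C_{2\ell},K_k) = \Omega\bigg( k \cdot \Big( \frac{k}{\log k} \Big)^{1/(2\ell-2)} \bigg)$$
as $k \to \infty$. In particular, $R(C_4,K_k) = \Omega\big( k^{3/2}/\sqrt{\log k} \big)$.
\end{theorem}

The bounds of Mubayi and Verstra\"ete~\cite{MV} for these three cycles have the same form, with $(\log k)^2$ in place of $\log k$.

\section{The construction}\label{sec:construction}

Here we describe the colouring behind Theorem~\ref{thm:two}, state the counting theorem on which its analysis rests, and sketch the proof. The relationship with earlier work is explained at the end of the section.

Our auxiliary graphs may have loops. A loop at $x$ places $x$ in its own neighbourhood $N(x)$, and contributes one to its degree. A set is \emph{independent} if it contains neither an edge nor a loop.

\begin{defn}\label{def:expander}
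A $d$-regular graph on $n$ vertices is a \emph{$K$-expander}, where $K \ge 1$, if
\begin{itemize}
\item[$(a)$] any two distinct vertices have at most one common neighbour, and
\item[$(b)$] every eigenvalue but the largest has absolute value at most $K\sqrt{d}$.
\end{itemize}
\end{defn}

Call $q$ \emph{admissible} if it is an odd power of $2$ (when $\ell \in \{2,3\}$) or an odd power of $3$ (when $\ell = 5$). For every admissible $q$ there is a generalised $(\ell+1)$-gon of order $(q,q)$ with a polarity. Its incidence graph is connected, has girth $2\ell+2$, and has non-trivial eigenvalues of absolute value at most $\sqrt{3q}$. The associated polarity graph is therefore a $C_{2\ell}$-free $2$-expander with
\begin{equation}\label{eq:polarity}
d = q+1 \qquad \text{and} \qquad n = 1 + q + \cdots + q^\ell;
\end{equation}
see~\cite{LUW}, and also~\cite{AR,MV}. Let $G$ be this graph, and let $V'$ be its set of vertices without loops. We will see below that $|V'| \ge n/2$ when $q$ is large.

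\begin{defn}\label{def:colouring}
Given $N \le |V'|$, choose injections $\phi_1,\phi_2 \colon [N] \to V'$ independently and uniformly at random. Colour an edge $uv$ of $K_N$ red if $\phi_1(u)\phi_1(v) \in E(G)$, blue if it is not red and $\phi_2(u)\phi_2(v) \in E(G)$, and green otherwise.
\end{defn}

The red and blue graphs are isomorphic to subgraphs of $G$, and so contain no $C_{2\ell}$. A green clique is a set whose images under $\phi_1$ and $\phi_2$ are both independent. We will rule out large green cliques using the following theorem.

\begin{theorem}\label{thm:count}
For each $K \ge 1$ there exists $C > 0$ such that the following holds. If $G$ is a $K$-expander with $n$ vertices and degree $d \ge C$, then $G$ has at most
$$\bigg( \frac{Cn}{k\sqrt{d}} \bigg)^k$$
independent sets of size $k$, for every $k \ge C (n/d) \log n$.
\end{theorem}

Alon and R\"odl~\cite{AR} proved such a bound for $k \ge C(n/d)(\log n)^2$, without needing~$(a)$. Their argument shows that every independent set lies in one of $\exp\big( O((n/d) (\log n)^2) \big)$ sets of size $O(M)$, where $M = n/\sqrt{d}$. When $k$ has order $(n/d)\log n$, a union bound over these sets costs a small power of $n$ for each vertex of the clique. With three cycles one can afford this loss, but with two one cannot.

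To avoid it, we will assign a \emph{bottleneck} to each independent set $I$, and apply the union bound separately for each size of bottleneck. Roughly speaking, a bottleneck is a set $U \supset I$ at which the usual procedure for shrinking a set around $I$ gets stuck. Suppose that the largest one has size about $M/\Delta$. Confining $I$ to a set of this size saves a factor of $\Delta$ for each vertex, so we can afford to spend $O((n/d) \log n \log \Delta)$ bits on finding such a set. The procedure is cheap enough provided that we start it from a set of size $\Delta^{O(1)} M$, and the difficulty lies in finding this starting point.

Here the bottleneck helps us: it supplies a pair of sets $S$ and $T$, each of size at least $M/\Delta$, with very few edges between them. We will locate this pair from a sample of only $O((n/d)\log \Delta)$ of its vertices. Suppose we know a set $P$ of density $\eta$ that contains most of $T$. For each vertex $x$, count the paths of length two that go from $x$, through $P$, to a random sample from $S$. After a suitable centring, this count is biased upwards for most $x \in S$, and the smaller $\eta$ is, the less noise there is. A sample of size $\sqrt{\eta} \, n/d$ turns out to be enough to produce a set of density $\eta/2$ containing most of $S$. We then exchange $S$ and $T$ and repeat; the sample sizes form a geometric series.

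The overall plan bears some resemblance to the work of Arag\~ao, Collares, Marciano, Martins and Morris~\cite{ACMMM} on set-colouring Ramsey numbers. As in their paper, each colour is pulled back along its own random map (an idea that originates in~\cite{AR}), and a union bound that is too expensive is replaced by one over bottleneck events, with a dyadic scale chosen separately for each configuration. The shrinking procedure goes back to Kleitman and Winston~\cite{KW}. The idea of describing a sparse pair of sets by scoring vertices against a small sample is, to our knowledge, due to OpenAI~\cite{O1,O2}, who used it in projective spaces with a loss of $(\log k)^{o(1)}$. What allows us to lose only a constant factor is that our score is linear in the sample, and can be iterated with smaller and smaller samples.

\section{The proof}\label{sec:proof}

Let $G$ be a $K$-expander with vertex set $V$, and set
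$$p = \frac{d}{n}, \qquad M = \frac{n}{\sqrt{d}} \qquad \text{and} \qquad \eps = \frac{1}{100}.$$
Let $\Delta_0$ be a sufficiently large constant depending on $K$, and assume that $d$ is sufficiently large in terms of $\Delta_0$. A \emph{scale} is a number $\Delta = 2^i \Delta_0$, with $i \ge 0$ an integer, such that $\Delta \le d^{1/40}$. Implicit constants depend only on $K$.

Property~$(a)$ gives $d(d-1) \le n-1$, so $1/p \ge d-1$. Property~$(b)$, applied to the component of $w$ orthogonal to the constant vector, gives
\begin{equation}\label{eq:mix}
\sum_{x \in V} \bigg( \sum_{z \in N(x)} w(z) - p \sum_{z \in V} w(z) \bigg)^2 \le K^2 d \sum_{z \in V} w(z)^2
\end{equation}
for every $w \colon V \to \mathbb{R}$. For a non-empty set $S \subset V$, define the relative degree
$$\rho_S(x) = \frac{|N(x) \cap S|}{p|S|}.$$
Taking $w$ to be the indicator of $S$ in~\eqref{eq:mix}, we obtain
\begin{equation}\label{eq:var}
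\sum_{x \in V} \big( \rho_S(x) - 1 \big)^2 \le \frac{K^2M^2}{|S|} \qquad \text{and} \qquad \big| \big\{ x : \rho_S(x) \le 1/2 \big\} \big| \le \frac{4K^2M^2}{|S|}.
\end{equation}

We will use Chernoff's inequality in the following form, which follows from~\cite[Theorem~2.1]{JLR}. If $Y$ is a binomial random variable, $u \le \nu$ and $0 < \tau \le \nu$, then
\begin{equation}\label{eq:chernoff}
\begin{aligned}
\Ex[Y] \ge u + \tau \quad & \Rightarrow \quad \Pr(Y \le u) \le e^{-\tau^2/4\nu},\\
\Ex[Y] \le u - \tau \quad & \Rightarrow \quad \Pr(Y \ge u) \le e^{-\tau^2/4\nu}.
\end{aligned}
\end{equation}

Now write $L(U) = \{ x \in V : \rho_U(x) \le \eps^2 \}$. A non-empty set $U$ is a \emph{bottleneck} for an independent set $I$ if
$$I \subset U \cap L(U) \qquad \text{and} \qquad |L(U)| \ge |U|/2.$$
By~\eqref{eq:var}, every bottleneck has size at most $3KM$. Our first lemma says that, until we meet a bottleneck, shrinking is cheap.

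\begin{lemma}\label{lem:shrink}
Let $\sigma > 0$ and $R \ge 2$, and let $W \subset V$ satisfy $|W| \le R\sigma$. There is a family of $R^{O(p^{-1}\log n)}$ sets of size at most $\sigma$ such that every independent set $I \subset W$ with no bottleneck larger than $\sigma$ is contained in one of them.
\end{lemma}

\begin{proof}
Start with $U = W$, and repeat the following step while $|U| > \sigma$. If there is a vertex $x \in I \setminus L(U)$, then record $x$ and replace $U$ by $U \setminus N(x)$. Otherwise, record the symbol $*$ and replace $U$ by $L(U)$. In both cases the new set contains $I$.

A step of the first kind multiplies $|U|$ by at most $1 - \eps^2 p$. In a step of the second kind we have $I \subset U \cap L(U)$, and $U$ is not a bottleneck, so $|L(U)| < |U|/2$. There are therefore at most $h = \lceil (\log R)/(\eps^2 p) \rceil$ steps. The final set is determined by $W$ and the record, and there are at most $(n+2)^h$ records.
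\end{proof}

Most of our work will go into the next lemma, which provides the starting sets $W$.

\begin{lemma}\label{lem:start}
For each scale $\Delta$ there is a family $\cW_\Delta$ of $\Delta^{O(p^{-1}\log n)}$ sets, each of size at most $\Delta^2 M$, with the following property. If $U$ and $L(U)$ both have size at least $M/\Delta$, then $L(U) \subset W$ for some $W \in \cW_\Delta$.
\end{lemma}

Fix a scale $\Delta$ until this lemma has been proved. Say that $(S,T)$ is a \emph{sparse pair} if
$$|S|, |T| \ge \frac{M}{\Delta} \qquad \text{and} \qquad \sum_{z \in T} |N(z) \cap S| \le \eps^2 p |S||T|.$$
This definition is symmetric in $S$ and $T$, and it is satisfied by the pair $(U,L(U))$ in Lemma~\ref{lem:start}. By Markov's inequality, every sparse pair satisfies
\begin{equation}\label{eq:markov}
\big| \big\{ z \in T : \rho_S(z) > \eps \big\} \big| \le \eps |T|.
\end{equation}
We say that a set $P$ is \emph{$\eta$-accurate for $(S,T)$} if
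\begin{equation}\label{eq:accurate}
|T \setminus P| \le \frac{|T|}{4}, \qquad |P| \le \eta n \qquad \text{and} \qquad \sum_{z \in P \,:\, \rho_S(z) > 2\eps} \big( \rho_S(z) - 1 \big)^2 \le \frac{M}{\Delta^4}.
\end{equation}
Note that the third condition is inherited by subsets of $P$.

Our first approximation comes from simply estimating degrees. For $\by \in V^m$, let
$$F(\by) = \big\{ x \in V : \text{at most $3\eps pm/2$ entries of $\by$ lie in $N(x)$} \big\}.$$
If $\by$ is uniform in $S^m$, then the number of entries in $N(x)$ is binomial with mean $pm\rho_S(x)$. Applying~\eqref{eq:chernoff} with $u = \nu = 3\eps pm/2$ and $\tau = \eps pm/2$, we find that
\begin{equation}\label{eq:filter}
\begin{aligned}
\rho_S(x) \le \eps \quad & \Rightarrow \quad \Pr\big( x \notin F(\by) \big) \le e^{-\eps pm/24},\\
\rho_S(x) \ge 2\eps \quad & \Rightarrow \quad \Pr\big( x \in F(\by) \big) \le e^{-\eps pm/24}.
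\end{aligned}
\end{equation}
Set $m_0 = \lceil 336 (\log \Delta)/(\eps p) \rceil$.

\begin{lemma}\label{lem:first}
For every sparse pair $(S,T)$ there exists $\by \in S^{m_0}$ such that $F(\by)$ is $\Delta^{-12}$-accurate for $(S,T)$, and $|T \setminus F(\by)| \le 2\eps|T|$.
\end{lemma}

\begin{proof}
Choose $\by \in S^{m_0}$ uniformly, and let $D_0 = \{ z : \rho_S(z) \le 2\eps \}$. The probabilities in~\eqref{eq:filter} are at most $\Delta^{-14}$. Hence, by~\eqref{eq:var}, the three random variables
$$\big| \{ z \in T : \rho_S(z) \le \eps \} \setminus F(\by) \big|, \qquad |F(\by) \setminus D_0| \qquad \text{and} \qquad \sum_{z \in F(\by) \setminus D_0} \big( \rho_S(z) - 1 \big)^2$$
have expectations at most $\Delta^{-14}|T|$, $\Delta^{-14} n$ and $K^2 \Delta^{-13} M$ respectively. Fix $\by$ such that each is at most four times the corresponding bound.

The third condition in~\eqref{eq:accurate} then holds, and $|T \setminus F(\by)| \le 2\eps|T|$ by~\eqref{eq:markov}. Finally, by~\eqref{eq:var} and since $\sqrt{d} \ge \Delta^{20}$, we have $|D_0| \le 4K^2\Delta M \le 4K^2\Delta^{-19} n$. Thus $|F(\by)| \le \Delta^{-12} n$.
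\end{proof}

We next define the step that improves an approximation. Given $P \subset V$ and a sequence $\by = (y_1,\ldots,y_m)$ of vertices, set $a(x) = |N(x) \cap P|$ and
$$Y(x) = \big| \big\{ i \in [m] : y_i \ne x \text{ and } N(x) \cap N(y_i) \cap P \ne \emptyset \big\} \big|.$$
For $\eta > 0$ and an integer $b$, define
$$Q_\eta(P,\by,b) = \big\{ x \in V : a(x) > 2\eta d \ \text{ or } \ Y(x) \ge pm \big( a(x) + b \big) \big\}.$$

\begin{lemma}\label{lem:halve}
Let $\Delta^5/\sqrt{d} \le \eta \le \Delta^{-12}$ and $m = \lceil \sqrt{\eta}/p \rceil$, and let $P$ be $\eta$-accurate for a sparse pair $(S,T)$. Then there exist $\by \in S^m$ and an integer $b$ with $|b| \le d$ such that the set $Q = Q_\eta(P,\by,b)$ satisfies
$$|S \setminus Q| \le 10\eps|S| \qquad \text{and} \qquad |Q| \le \eta n/2.$$
\end{lemma}

\begin{proof}
Write $f = \rho_S - 1$, so that $\sum_z f(z)^2 \le K^2 \Delta M$ by~\eqref{eq:var}. Define
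$$\theta = \frac{pM}{\Delta} = \frac{\sqrt{d}}{\Delta}, \qquad \beta = p\sum_{z \in P} f(z) \qquad \text{and} \qquad h(x) = \sum_{z \in N(x) \cap P} f(z) - \beta.$$
We will use the sample to estimate $h$. The following claim shows that this function picks out $S$.

\begin{claim}\label{claim:signal}
All but at most $9\eps|S|$ vertices $x \in S$ satisfy $h(x) \ge \theta/3$, and at most $\Delta^4 M$ vertices $x \in V$ satisfy $h(x) > \theta/9$.
\end{claim}

\begin{proof}[Proof of claim]
By~\eqref{eq:mix}, we have $\sum_x h(x)^2 \le K^4 d \Delta M$. So at most $81K^4\Delta^3 M \le \Delta^4 M$ vertices satisfy $h(x) > \theta/9$, which proves the second assertion.

For the first, let $D = \{ z \in P : \rho_S(z) \le 2\eps \}$. By~\eqref{eq:markov} and~\eqref{eq:accurate}, we have $|D| \ge (3/4 - \eps)|T|$, and so $p|D| \ge 2\theta/3$. Write $h = h_1 + h_2$, where $h_1$ and $h_2$ are defined in the same way as $h$, with $D$ and $P \setminus D$ respectively in place of $P$ in both sums. Since $-1 \le f \le -1 + 2\eps$ on $D$,
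$$h_1(x) \ge (1 - 2\eps) p|D| - |N(x) \cap D|.$$
Moreover,
$$\sum_{x \in S} |N(x) \cap D| = p|S| \sum_{z \in D} \rho_S(z) \le 2\eps p|S||D|,$$
so all but at most $8\eps|S|$ vertices $x \in S$ satisfy $|N(x) \cap D| \le p|D|/4$. For each of these we have $h_1(x) \ge (3/4 - 2\eps)p|D| \ge 4\theta/9$.

On the other hand, \eqref{eq:mix} and~\eqref{eq:accurate} give $\sum_x h_2(x)^2 \le K^2 d M/\Delta^4$. The number of vertices with $|h_2(x)| > \theta/9$ is therefore at most $81K^2 M/\Delta^2 \le \eps|S|$, and the claim follows.
\end{proof}

Next, let $B = \{ x : a(x) > 2\eta d \}$. Since $p|P| \le \eta d$, it follows from~\eqref{eq:mix} that
\begin{equation}\label{eq:B}
|B| \le \frac{K^2 d \cdot \eta n}{(\eta d)^2} = \frac{K^2}{\eta^2 d} \cdot \eta n \le K^2\Delta^{-10} \eta n.
\end{equation}
Recall that $\eta d \ge \Delta^5\sqrt{d}$. In particular $\theta \le \eta d$, and by the Cauchy--Schwarz inequality,
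$$|\beta| \le p \sqrt{\eta n \cdot K^2 \Delta M} = K \sqrt{\eta d \cdot \Delta \sqrt{d}} \le \eta d.$$
As $\theta \ge 18$, we may choose an integer $b$ such that
$$\beta + \frac{3\theta}{18} \le b \le \beta + \frac{4\theta}{18},$$
and it satisfies $|b| \le 2\eta d \le d$.

Now choose $\by \in S^m$ uniformly at random, and fix $x \in V \setminus B$. The variable $Y(x)$ is binomial. By property~$(a)$, each $y \ne x$ has at most one neighbour in $N(x) \cap P$, and hence
$$\Ex[Y(x)] = \frac{m}{|S|} \sum_{z \in N(x) \cap P} \big| (N(z) \cap S) \setminus \{x\} \big| = pm \bigg( a(x) + \beta + h(x) - \frac{\mathbf{1}_S(x) \, a(x)}{p|S|} \bigg).$$
The last term is small, since
$$\frac{a(x)}{p|S|} \le \frac{2\eta d}{\theta} = 2\eta\Delta^2\theta \le \frac{\theta}{18}.$$
Set $u = pm(a(x) + b)$, $\tau = pm\theta/18$ and $\nu = 4pm\eta d$, and note that $u,\tau \le \nu$. If $h(x) \ge \theta/3$ then $\Ex[Y(x)] \ge u + \tau$, and if $h(x) \le \theta/9$ then $\Ex[Y(x)] \le u - \tau$. By~\eqref{eq:chernoff}, the probability that $x \notin Q$ in the first case, or that $x \in Q$ in the second, is at most
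$$\exp\bigg( - \frac{\tau^2}{4\nu} \bigg) = \exp\bigg( - \frac{pm}{5184 \Delta^2 \eta} \bigg) \le \exp\big( - \eta^{-1/4} \big) \le \eta^2,$$
where we used $pm \ge \sqrt{\eta}$ and $\eta \le \Delta^{-12}$.

By Markov's inequality, there is a choice of $\by$ for which at most $3\eta^2|S|$ vertices of $S$ suffer the first kind of error, and at most $3\eta^2 n$ vertices of $V$ suffer the second. Since $B \subset Q$, Claim~\ref{claim:signal} gives $|S \setminus Q| \le (9\eps + 3\eta^2)|S| \le 10\eps|S|$. Together with~\eqref{eq:B} and the inequality $\eta n \ge \Delta^5 M$, it also gives
$$|Q| \le |B| + \Delta^4 M + 3\eta^2 n \le \big( K^2\Delta^{-10} + \Delta^{-1} + 3\eta \big) \eta n \le \frac{\eta n}{2},$$
as required.
\end{proof}

Applying Lemma~\ref{lem:halve} to the two sides of a sparse pair in turn yields the following.

\begin{lemma}\label{lem:locate}
There is a family $\cP$ of $\Delta^{O(p^{-1}\log n)}$ sets, each of size at most $\Delta^6 M$, such that for every sparse pair $(S,T)$ there exists $P \in \cP$ with $|S \setminus P| \le |S|/4$.
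\end{lemma}

\begin{proof}
Let $\eta_i = 2^{-i}\Delta^{-12}$, and let $j$ be minimal such that $\eta_j < \Delta^5/\sqrt{d}$. Then $1 \le j \le \log_2 d$. Let $j'$ be the odd element of $\{j-1,j\}$, and observe that $\eta_{j'} n \le 2\Delta^5 M \le \Delta^6 M$.

Suppose we are given $\by,\by' \in V^{m_0}$ and, for each $0 \le i < j$, a sequence $\by^{(i)}$ of $\lceil \sqrt{\eta_i}/p \rceil$ vertices and an integer $b_i$ with $|b_i| \le d$. Define $P_0 = F(\by)$ and
$$P_{i+1} = Q_{\eta_i}\big( P_i, \by^{(i)}, b_i \big) \cap \begin{cases} F(\by') & \text{if $i$ is even,}\\ F(\by) & \text{if $i$ is odd.} \end{cases}$$
Let $\cP$ consist of those sets $P_{j'}$ obtained in this way that have size at most $\Delta^6 M$. Since $\sum_i \sqrt{\eta_i} \le 1$ and $j \le 1/p$, the sequences $\by^{(i)}$ have total length at most $2/p$. Hence
$$|\cP| \le n^{2m_0 + 2/p} (2d+1)^j = n^{O(p^{-1}\log \Delta)} = \Delta^{O(p^{-1}\log n)}.$$

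Given a sparse pair $(S,T)$, let $\by$ and $\by'$ be provided by Lemma~\ref{lem:first} for $(S,T)$ and $(T,S)$ respectively. We show by induction that the remaining data can be chosen so that $P_i$ is $\eta_i$-accurate for $(S,T)$ when $i$ is even, and for $(T,S)$ when $i$ is odd. This is true for $i = 0$.

Suppose that it is true for some even $i < j$, the odd case being symmetric, and choose $\by^{(i)}$ and $b_i$ using Lemma~\ref{lem:halve}. Then $|P_{i+1}| \le \eta_{i+1} n$, and
$$|S \setminus P_{i+1}| \le 10\eps|S| + |S \setminus F(\by')| \le 12\eps|S| \le |S|/4.$$
The third condition in~\eqref{eq:accurate}, for the pair $(T,S)$, holds because $P_{i+1} \subset F(\by')$. This completes the induction, and $P_{j'}$ is the desired member of $\cP$.
\end{proof}

So far we have captured most of $S$, whereas Lemma~\ref{lem:start} asks for all of $L(U)$. For this we need one much larger sample. We can afford it because it is drawn from a member of $\cP$, and a positive proportion $\Delta^{-O(1)}$ of that set lies in $U$.

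\begin{proof}[Proof of Lemma~\ref{lem:start}]
Set $m = \lceil 48 (\log n)/(\eps p) \rceil$, and fix $P \in \cP$. Consider a set $U$ with $|U| \ge M/\Delta$ and $|U \setminus P| \le |U|/4$, and say that $\by \in P^m$ is \emph{good for $U$} if
$$L(U) \subset F(\by) \qquad \text{and} \qquad |F(\by)| \le \Delta^2 M.$$
Let $S = U \cap P$, so that $|S| \ge |U|/2 \ge M/(2\Delta)$, and $\rho_S(x) \le 2\eps^2 \le \eps$ for every $x \in L(U)$. For $\by$ uniform in $S^m$, the probabilities in~\eqref{eq:filter} are at most $n^{-2}$. So with probability at least $1/2$ we have
$$L(U) \subset F(\by) \subset \big\{ x : \rho_S(x) < 2\eps \big\},$$
and by~\eqref{eq:var} the last set has size at most $8K^2\Delta M \le \Delta^2 M$. Since $|S|/|P| \ge \Delta^{-8}$, a proportion at least $\Delta^{-8m}/2$ of the sequences in $P^m$ are good for $U$.

Pick $\lceil 2n\Delta^{8m} \rceil$ elements of $P^m$ independently and uniformly. The probability that none is good for a given $U$ is at most $e^{-n}$, and there are at most $2^n$ sets $U$. We may therefore fix a choice that includes a good sequence for each such $U$.

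Do this for every $P \in \cP$, and let $\cW_\Delta$ consist of the resulting sets $F(\by)$ that have size at most $\Delta^2 M$. Then $|\cW_\Delta| = \Delta^{O(p^{-1}\log n)}$. If $U$ is as in the statement, then $(U,L(U))$ is a sparse pair, so Lemma~\ref{lem:locate} provides $P \in \cP$ with $|U \setminus P| \le |U|/4$. Hence $L(U)$ lies in a member of $\cW_\Delta$.
\end{proof}

We are now in a position to count independent sets.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
For each scale $\Delta$, set $\sigma_\Delta = 3K\Delta_0 M/\Delta$. Let $\cC_\Delta$ be the union, over $W \in \cW_\Delta$, of the families given by Lemma~\ref{lem:shrink} with $\sigma = \sigma_\Delta$ and $R = \Delta^3$.

Let $\Delta_*$ be the largest scale. Then $n/\sigma_{\Delta_*} \le \Delta_*\sqrt{d} \le \Delta_*^{22}$, and we add to $\cC_{\Delta_*}$ the family given by Lemma~\ref{lem:shrink} with $W = V$, $\sigma = \sigma_{\Delta_*}$ and $R = \Delta_*^{22}$. There is a constant $A = A(K)$ such that, for every scale $\Delta$, the family $\cC_\Delta$ consists of at most $\Delta^{Ap^{-1}\log n}$ sets of size at most $\sigma_\Delta$.

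We claim that each independent set $I$ lies in a member of some $\cC_\Delta$. If $I$ has no bottleneck of size at least $2M/\Delta_*$, then it lies in one of the sets that we added to $\cC_{\Delta_*}$. Otherwise, let $U$ be a largest bottleneck for $I$, and let $\Delta$ be the smallest scale with $|U| \ge 2M/\Delta$. Then $|U| \le \sigma_\Delta$: if $\Delta = \Delta_0$ this is the bound $|U| \le 3KM$, and if $\Delta > \Delta_0$ then $|U| < 4M/\Delta$. Since $|L(U)| \ge |U|/2 \ge M/\Delta$, Lemma~\ref{lem:start} gives $W \in \cW_\Delta$ with $I \subset L(U) \subset W$. The claim now follows from Lemma~\ref{lem:shrink}.

Consequently, if $k \ge Ap^{-1}\log n + 1$, then the number of independent $k$-sets is at most
$$\sum_\Delta |\cC_\Delta| \bigg( \frac{e\sigma_\Delta}{k} \bigg)^k \le \bigg( \frac{3eK\Delta_0 M}{k} \bigg)^k \sum_\Delta \frac{1}{\Delta} \le \bigg( \frac{3eK\Delta_0 n}{k\sqrt{d}} \bigg)^k,$$
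where the sums are over all scales. This proves the theorem, for $C$ large enough.
\end{proof}

It only remains to return to the colouring of Section~\ref{sec:construction}.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $C$ be the constant given by Theorem~\ref{thm:count} for $K = 2$, and let $k$ be large. With $n$ and $d$ as in~\eqref{eq:polarity}, let $q$ be the largest admissible number such that $C(n/d)\log n \le k$. Consecutive admissible numbers differ by a factor of at most $9$, so
\begin{equation}\label{eq:q}
k = \Theta\Big( \frac{n}{d} \log n \Big) \qquad \text{and} \qquad q = \Theta\bigg( \Big( \frac{k}{\log k} \Big)^{1/(\ell-1)} \bigg).
\end{equation}
Let $G$ be the corresponding polarity graph, and let $\Lambda$ be its set of vertices with loops. Two distinct vertices of $\Lambda$ cannot be adjacent, since both would then be common neighbours of the pair. If $|\Lambda| \ge n/2$, we would therefore have $\rho_\Lambda(x) \le 2/d \le 1/2$ for all $x \in \Lambda$, and~\eqref{eq:var} would give $|\Lambda| \le 4M < n/2$. Thus $|V'| \ge n/2$, as promised.

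Consider the colouring of Definition~\ref{def:colouring}. For each $k$-set $X \subset [N]$ and $i \in \{1,2\}$, the set $\phi_i(X)$ is a uniformly random $k$-subset of $V'$. By Theorem~\ref{thm:count},
\begin{equation}\label{eq:indep}
\Pr\big( \phi_i(X) \text{ is independent} \big) \le \bigg( \frac{Cn}{k\sqrt{d}} \bigg)^k \bigg( \frac{2k}{n} \bigg)^k = \bigg( \frac{2C}{\sqrt{d}} \bigg)^k.
\end{equation}
Take $N = \lfloor n/2 \rfloor$. As $\phi_1$ and $\phi_2$ are independent, the expected number of green copies of $K_k$ is at most
$$\binom{N}{k} \bigg( \frac{4C^2}{d} \bigg)^k \le \bigg( \frac{2eC^2 n}{dk} \bigg)^k \le \bigg( \frac{2eC}{\log n} \bigg)^k < 1.$$
Hence $R(C_{2\ell},C_{2\ell},K_k) > \lfloor n/2 \rfloor$. Since $n \ge q^\ell$, the lower bound follows from~\eqref{eq:q}.

The upper bound is from~\cite{AR}; we recall the short argument. Suppose that a colouring of $K_N$ has no red or blue $C_{2\ell}$, and let $\Gamma$ be the graph of red and blue edges. By the theorem of Bondy and Simonovits~\cite{BS}, every set of $t$ vertices spans $O(t^{1+1/\ell})$ edges of $\Gamma$. So $\Gamma$ has an induced subgraph with at least $N/2$ vertices and maximum degree at most $D = \Theta(N^{1/\ell})$, in which each neighbourhood spans $O(D^{3/2})$ edges.

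Alon, Krivelevich and Sudakov~\cite{AKS} proved that a graph of maximum degree at most $D$, whose neighbourhoods each span at most $D^2/f$ edges (where $2 \le f \le D^2$), has chromatic number $O(D/\log f)$. There is therefore a green clique of size $\Omega(N^{1-1/\ell}\log N)$, which gives the claimed bound.
\end{proof}

\section{A single cycle}\label{sec:one}

For Theorem~\ref{thm:one} we discard the map $\phi_2$, and compensate by taking fewer vertices. The red graph is then a random induced subgraph of $G$, which is the construction of Mubayi and Verstra\"ete~\cite{MV}. The improvement comes entirely from Theorem~\ref{thm:count}.

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Choose $C$, $q$ and $G$ as in the proof of Theorem~\ref{thm:two}, and set
$$N = \bigg\lfloor \frac{k\sqrt{d}}{6C} \bigg\rfloor.$$
By~\eqref{eq:q} we have $N = O\big( n (\log n)/\sqrt{d} \big)$, so $N \le n/2 \le |V'|$ when $k$ is large. Define the red edges of $K_N$ as in Definition~\ref{def:colouring}, and colour all other edges green. There is no red $C_{2\ell}$, and by~\eqref{eq:indep} the expected number of green copies of $K_k$ is at most
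$$\bigg( \frac{eN}{k} \cdot \frac{2C}{\sqrt{d}} \bigg)^k \le \Big( \frac{e}{3} \Big)^k < 1.$$
Thus $R(C_{2\ell},K_k) > N = \Omega(k\sqrt{q})$, and the theorem follows from~\eqref{eq:q}.
\end{proof}

\section{Concluding remarks}

The bounds on $R(C_4,K_k)$ still differ by a polynomial factor. We do not expect random subsets of the polarity graph to do better than Theorem~\ref{thm:one}, since that graph has independent sets of size $\Omega(q^{3/2})$, see~\cite{MW}. Further progress seems to require a different graph.

Alon and R\"odl~\cite{AR} also studied complete bipartite graphs $K_{s,t}$ with $t > (s-1)!$, using norm graphs. Here too they found the order of magnitude when there are at least three bipartite graphs, and left a polylogarithmic gap when there are two. We believe that the analogue of Theorem~\ref{thm:two} holds.

\begin{conj}
For every $s \ge 3$ and $t > (s-1)!$, we have
$$R(K_{s,t},K_{s,t},K_k) = \Theta\bigg( \Big( \frac{k}{\log k} \Big)^s \bigg).$$
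\end{conj}

Norm graphs satisfy property~$(b)$ of Definition~\ref{def:expander}, but for $s \ge 3$ they are far from satisfying~$(a)$. The essential use of~$(a)$ is in Lemma~\ref{lem:halve}, where it ensures that each sampled vertex is joined to $x$ by at most one path of length two. When codegrees are large, a single sampled vertex can contribute many such paths, and one would need to understand how the common neighbourhoods of pairs meet the set $P$.

\end{document}
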